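\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cR{\mathcal R}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Anosov's theorem under the square Dini condition]{Anosov's ergodicity theorem under the square Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

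\begin{document}

\begin{abstract}
The classical proof that a volume-preserving Anosov diffeomorphism is ergodic requires the modulus of continuity $\omega$ of its derivative to satisfy the Dini condition. We prove that it is enough for $\omega^2$ to satisfy it: in every dimension, and with no bunching assumption, such a diffeomorphism is Bernoulli. This square Dini condition is exactly the condition under which the past and the future always have finite mutual information. The proof of ergodicity uses neither distortion estimates nor the invariant foliations. It rests on an inequality for the heat flow, which shows that the boundary of a non-trivial invariant set, seen at scale $r$, has size at least a multiple of $\exp(-C\int_r^1\omega(s)^2/s\,ds)$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Anosov's theorem \cite{An} is one of the starting points of smooth ergodic theory: a volume-preserving Anosov diffeomorphism of a compact connected manifold is ergodic, provided that its derivative is H\"older continuous (see e.g.\ \cite[Chapter~6]{BS}). The regularity of the derivative is used to bound the distortion of the unstable Jacobian along nearby orbits. This bound makes the invariant foliations absolutely continuous, so that Hopf's argument applies. The same bound underlies Liv\v{s}ic's theorem and the Ma\~n\'e lemma, and it holds whenever the modulus of continuity satisfies the Dini condition. Jenkinson \& Zhao \cite{JZ} recently showed that no weaker modulus suffices for these two results, or for the distortion bound itself.

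In this paper we show that Anosov's theorem holds well beyond that threshold. It is enough for the \emph{square} of the modulus to satisfy the Dini condition, and the diffeomorphism is then Bernoulli. We also show that this condition is sharp for the strong form of asymptotic independence that we obtain.

To state the results, let $M$ be a compact connected Riemannian manifold of dimension $d\ge2$, whose volume $m$ has total mass $1$; every smooth probability density arises in this way. As in \cite{JZ}, a \emph{concave modulus} is a continuous, non-decreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ which vanishes only at $0$. A $C^1$ diffeomorphism $T$ of $M$ is \emph{of class $C^{1,\omega}$} if, in a finite smooth atlas, its derivative has modulus of continuity a multiple of $\omega$. This class is closed under composition and inversion. The modulus is \emph{Dini} if $\int_0^1\omega(r)/r\,dr<\infty$, and \emph{square Dini} if
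\[
\int_0^1\frac{\omega(r)^2}{r}\,dr<\infty .
\]
Thus a modulus equal to $(\log(1/r))^{-p}$ near $0$ is Dini when $p>1$, and square Dini when $p>1/2$.

For Dini moduli, Boukhecham \cite{Bou} proved that hyperbolic attractors have a unique physical measure, which gives Anosov's theorem in that class; see also Ding, Gan \& Tong \cite{DGT} on SRB measures under the Dini condition. In class $C^1$ the invariant foliations need not be absolutely continuous, as Robinson \& Young \cite{RY} showed. More is known for one-sided systems, where a measure can be described by a normalised Jacobian, or $g$-function. Berbee \cite{Be} proved uniqueness of $g$-measures slightly beyond summable variation, and Johansson \& \"Oberg \cite{JO} proved it for square summable variation. The exponent $2$ cannot be increased \cite{BHS}, and there are non-ergodic $C^1$ expanding maps of the circle preserving Lebesgue measure \cite{Qu}. These arguments do not transfer to diffeomorphisms, since the usual reduction of the unstable Jacobian to a $g$-function itself requires summable variation.

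Our main result is the following.

\begin{thm}\label{thm:main}
Let $\omega$ be square Dini, and let $T:M\to M$ be a volume-preserving Anosov diffeomorphism of class $C^{1,\omega}$. Then $(T,m)$ is ergodic, and is isomorphic to a Bernoulli shift.
\end{thm}

The Bernoulli property comes from a stronger one. Let $\cP$ be a Markov partition for $T$ in the sense of \cite{Bow}, and let $\xi_t(x)$ be the element of $\cP$ containing $T^tx$. For $n\ge0$, let $I(n)\in[0,\infty]$ be the mutual information, with respect to $m$, between $(\xi_t)_{t<0}$ and $(\xi_t)_{t\ge n}$. If $I(0)<\infty$, then the joint law of the past and the future is absolutely continuous with respect to the product of their laws; this is a form of local product structure for the volume. If $I(n)\to0$, then $\cP$ is weak Bernoulli. For these properties the square Dini condition cannot be weakened.

\begin{thm}\label{thm:sharp}
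For a concave modulus $\omega$, the following are equivalent:
\begin{itemize}
\item[(a)] $\omega$ is square Dini;
\item[(b)] for every volume-preserving Anosov diffeomorphism of class $C^{1,\omega}$ of a compact connected manifold, and every Markov partition, $I(0)<\infty$ and $I(n)\to0$;
\item[(c)] for every area-preserving Anosov diffeomorphism of class $C^{1,\omega}$ of $\T^2$, and every Markov partition, $I(0)<\infty$.
\end{itemize}
\end{thm}

The main step towards both theorems is a lower bound for the boundary of an invariant set, valid for every modulus. For a measurable set $A\subset M$, let
\[
W_A(r):=r^{-d}\iint_{\dist(x,x')<r}|1_A(x)-1_A(x')|\,dm(x)\,dm(x').
\]
By Lebesgue's density theorem, $W_A(r)\to0$ as $r\to0$.

\begin{thm}\label{thm:wall}
Let $\omega$ be a concave modulus, and let $T:M\to M$ be a volume-preserving Anosov diffeomorphism of class $C^{1,\omega}$. There is $C>0$ such that for every $T$-invariant set $A$ with $0<m(A)<1$, there is $c_A>0$ with
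\[
W_A(r)\ \ge\ c_A\exp\Big(-C\int_r^1\frac{\omega(s)^2}{s}\,ds\Big)\qquad\text{for all small }r>0 .
\]
In particular, if $\omega$ is square Dini then every iterate of $T$ is ergodic.
\end{thm}

To prove Theorem~\ref{thm:wall}, we smooth $1_A$ by the heat flow, and consider the energy of its unstable derivatives minus that of its stable derivatives, summed over all scales below $r$. A linear hyperbolic map decreases this quantity in two ways: by a flux through the scale $r$, and by a dissipation involving mixed derivatives. We show that a conservative non-linearity of size $\eps$ increases it by at most a fraction of the dissipation, plus $O(\eps^2W_A(r))$. As $A$ is invariant, the flux is $O(\eps^2W_A(r))$, and the flux controls the rate at which $W_A$ decays. Only round balls and a single iterate of the map are involved, so different rates of expansion cause no difficulty.

Several of the tools are borrowed. The signed energy is a non-linear relative of the escape functions of Faure, Roy \& Sj\"ostrand \cite{FRS}. The computations are in the style of Bakry \& \'Emery \cite{BE}, and can be read in terms of stochastic localization \cite{El}. The energy is weighted by a function with concave reciprocal, as in Lata{\l}a \& Oleszkiewicz \cite{LO}, and one step is a Bellman function proof of a Carleson embedding (cf.\ \cite{NTV}). The example in Theorem~\ref{thm:sharp} uses the second order decrease of a Lyapunov exponent under conservative perturbation, as in \cite{BB,SW}.

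Section~\ref{sec:energy} contains the energy inequality, which is a statement about $\R^d$. We deduce Theorem~\ref{thm:wall} in Section~\ref{sec:sets}. In Section~\ref{sec:bernoulli} we prove Theorem~\ref{thm:main} and the implication (a)$\Rightarrow$(b) of Theorem~\ref{thm:sharp}. Section~\ref{sec:sharp} completes the proof of Theorem~\ref{thm:sharp}, and ends with some remarks.

\section{An energy inequality}\label{sec:energy}

Throughout this section we fix $K\ge1$ and signs $\sigma_1,\dots,\sigma_d\in\{1,-1\}$. A pair $(i,j)$ is \emph{mixed} if $\sigma_i\ne\sigma_j$. The constants $c,C>0$, and those implicit in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $d$ and $K$.

A \emph{configuration} $(\rho,Z,\chi)$ consists of measurable functions $\rho:\R^d\to[1/2,2]$ and $Z:\R^d\to\{0,1\}$, and a compactly supported $C^1$ function $\chi:\R^d\to[0,1]$. Let $\gamma_\tau$ be the Gaussian density with covariance $\tau I$. We define functions of $(y,\tau)\in\R^d\times(0,\infty)$ by
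\[
a:=\gamma_\tau*\rho,\qquad \langle g\rangle:=\frac{\gamma_\tau*(\rho g)}{a},\qquad u:=\langle Z\rangle,\qquad w:=u(1-u),\qquad \varphi:=w^{-1/2}.
\]
Thus $\langle\cdot\rangle$ is expectation for a probability measure with density at most $4\gamma_\tau(y-\cdot)$; we write $\Cov$ for its covariance. We regard $\varphi$ as a function of $u$, with derivatives $\varphi'$ and $\varphi''$. Subscripts $i,j,k$ on functions of $(y,\tau)$ denote \emph{rescaled} derivatives:
\[
g_j:=\sqrt\tau\,\frac{\partial g}{\partial y_j},\qquad \partial g:=(g_1,\dots,g_d).
\]
Components of vector and matrix fields are written as superscripts.

Given $r>0$, set $\eta(y):=\exp(-\dist(y,\supp\chi)/r)$, and for $0<\tau\le r^2$ set $h:=\gamma_{r^2-\tau}*\chi$ and $n:=ah$. Define
\begin{align*}
\cE&:=\int_0^{r^2}\!\!\int n\,\varphi\sum_j\sigma_ju_j^2\,dy\,\frac{d\tau}{\tau},&
\cW&:=r^{-d}\iint|Z(z)-Z(z')|\,\eta(z)\,e^{-|z-z'|/r}\,dz\,dz',\\
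\cF&:=\int a\chi\,\varphi\,|\partial u|^2\,dy\,\Big|_{\tau=r^2},&
\cV&:=\int a\chi\,w\,dy\,\Big|_{\tau=r^2}.
\end{align*}
If $Z$ is almost everywhere constant, all four are taken to be $0$; otherwise $0<u<1$. The integral $\cE$ converges absolutely, by Lemma~\ref{lem:budget} below. Note that $\cE$ and $\cV$ are additive in $\chi$.

\begin{prop}\label{prop:energy}
There is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $r>0$. Let $\Lambda$ be a diagonal matrix of trace zero, whose entries satisfy $K^{-1}\le\sigma_i\lambda_i\le K$. Let $X:\R^d\to\R^d$ be $C^1$, let $(\rho,Z,\chi)$ be a configuration, and suppose that
\[
\|DX\|\le K\eps,\qquad |\dv X|\le K\eps^2,\qquad|\rho-1|\le K\eps^2,\qquad|\nabla\chi|\le K\eps^2/r .
\]
For $0\le\theta\le1$ let $\Phi_\theta:=e^{\theta\Lambda}\circ(\mathrm{id}+\theta X)$. Let $\cE_\theta,\cF_\theta,\cV_\theta,\cW_\theta$ be the above quantities for the configuration $(\rho/\det D\Phi_\theta,\,Z,\,\chi)\circ\Phi_\theta^{-1}$. Then
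\begin{gather}
\cE_1-\cE_0+c\int_0^1\cF_\theta\,d\theta\ \le\ C\eps^2\int_0^1\cW_\theta\,d\theta,\label{eq:energy}\\
\Big|\frac{\partial\cV_\theta}{\partial\theta}\Big|+\Big|r\frac{\partial\cV_\theta}{\partial r}\Big|\ \le\ C\big(\cF_\theta+\eps^2\cW_\theta\big).\label{eq:V}
\end{gather}
\end{prop}

We first collect the formulae needed for the proof, suppressing $\theta$ from the notation. As $\det D\Phi_\theta=1+O(\eps^2)$, the bounds on $\rho$ and $\nabla\chi$ hold for all $\theta$, with larger constants. In particular, the first and second rescaled derivatives of $\log a$ are $O(\eps^2)$. Since $\log\eta$ is $r^{-1}$-Lipschitz, $\gamma_{r^2-\tau}*\eta\asymp\eta$, and so
\begin{equation}\label{eq:weight}
n\lesssim\eta,\qquad|\partial n|\lesssim\eps^2\eta .
\end{equation}

The isotopy $\Phi_\theta$ has velocity field $v(z)=\Lambda z+R(z)$, where $R=e^{\theta\Lambda}X\circ\Phi_\theta^{-1}$ satisfies $\|DR\|\lesssim\eps$. Let
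\[
q:=\tau^{-1/2}\Cov(Z,v),\qquad p:=\tau^{-1/2}\Cov(Z,R),\qquad S^{ij}:=\frac{\partial\langle v^i\rangle}{\partial y_j},\qquad N^{ij}:=\Big\langle\frac{\partial R^i}{\partial z_j}\Big\rangle .
\]
Differentiating the Gaussian kernel gives $\langle g\rangle_j=\tau^{-1/2}\Cov(g,z_j)$. Therefore
\begin{equation}\label{eq:qS}
q^i=\lambda_iu_i+p^i,\qquad S=\Lambda+N+O(\eps^2),\qquad |N|+|\partial N|\lesssim\eps .
\end{equation}
Indeed, the second formula holds without error when $\rho=1$, by Gaussian integration by parts, and replacing $1$ by $\rho$ changes each term by $O(\eps^2)$. H\"older's inequality gives $|\Cov(Z,g)|\le(2w)^{3/4}\langle g^4\rangle^{1/4}$. Each derivative of $u$ or $p$ is a sum of such covariances multiplied by bounded moments, so
\begin{equation}\label{eq:point}
|\partial^\ell u|\lesssim w^{3/4}\quad(1\le\ell\le3),\qquad|\partial^\ell p|\lesssim\eps w^{3/4}\quad(0\le\ell\le2).
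\end{equation}
As $|\varphi'|\lesssim\varphi/w$ and $|\varphi''|\lesssim\varphi/w^2$, all the integrands below are bounded multiples of an exponentially decaying weight, up to a factor of linear growth in $y$. This justifies the integrations by parts and the differentiations under the integral sign. Finally,
\begin{equation}\label{eq:top}
\int\eta\,\big(w+|\partial u|+|q|\big)\,dy\lesssim\cW\qquad\text{at }\tau=r^2 .
\end{equation}
To see this, write each covariance as a double integral of $\frac12(Z(z)-Z(z'))(g(z)-g(z'))$, and use
$\int\eta(y)\gamma_{r^2}(y-z)\gamma_{r^2}(y-z')\,dy\lesssim\eta(z)e^{|z-z'|/r}\gamma_{2r^2}(z-z')$.

Define $\cL G:=\frac\tau a\big(\partial_\tau-\frac12\Delta\big)(aG)$. As $h$ solves the backward heat equation,
\begin{equation}\label{eq:dtau}
\tau\,\partial_\tau\int nG\,dy=\int n\,\cL G\,dy .
\end{equation}
We have $\cL\langle g\rangle=0$, $\cL(fg)=f\cL g+g\cL f-\partial f\cdot\partial g$, and $\cL\psi(u)=-\frac12\psi''(u)|\partial u|^2$. If $\cL g=0$, then $\cL g_i=\frac12g_i+\sum_j(\log a)_{ij}\,g_j$. Hence
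\begin{equation}\label{eq:Lrules}
\cL u_i=\tfrac12u_i+O(\eps^2|\partial u|),\qquad\cL q^i=-\tfrac12q^i+\sum_jS^{ij}u_j,\qquad\cL p^i=-\tfrac12p^i+O(\eps|\partial u|),
\end{equation}
and, for any $f$ and $g$,
\begin{equation}\label{eq:Lphi}
\cL(\varphi fg)=\varphi\,(f\cL g+g\cL f)-\sum_j\Gamma_j(f,g),
\end{equation}
where
\[
\Gamma_j(f,g):=\varphi f_jg_j+\varphi'u_j(fg_j+gf_j)+\tfrac12\varphi''u_j^2fg .
\]
The reason for our choice of $\varphi$ is that $\Gamma_j$ is positive. Indeed $(1/\varphi)''=-\frac14w^{-3/2}$, so $\varphi''-2\varphi'^2/\varphi=\varphi/(4w^2)$, and
\begin{equation}\label{eq:Gamma}
\Gamma_j(g):=\Gamma_j(g,g)=\varphi\Big(g_j+\frac{\varphi'}{\varphi}u_jg\Big)^2+\frac{\varphi\,u_j^2g^2}{8w^2}\ \asymp\ \varphi\Big(g_j^2+\frac{u_j^2g^2}{w^2}\Big).
\end{equation}

Set
\[
\mathcal G:=\varphi|\partial u|^2+\sum_{i,j}\Gamma_j(u_i),\qquad
\cR:=\eps^2\mathcal G+\varphi|p|^2+\sum_{i,j}\Gamma_j(p^i)+w^{3/2}|\partial^2N|^2 .
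\]
Every error term in the proof of \eqref{eq:energy} will be bounded by $\eta\cR$. The next lemma shows that such terms can be summed over all scales.

\begin{lem}\label{lem:budget}
We have
\[
\int_0^{r^2}\!\!\int\eta\,\mathcal G\,dy\,\frac{d\tau}\tau\lesssim\cW,\qquad\int_0^{r^2}\!\!\int\eta\,\cR\,dy\,\frac{d\tau}\tau\lesssim\eps^2\cW .
\]
\end{lem}

\begin{proof}
The weight $\tilde n:=a\cdot(\gamma_{r^2-\tau}*\eta)$ is comparable to $\eta$, and satisfies \eqref{eq:dtau}. Write $[G]:=\int_{\tau_1}^{r^2}\int\tilde nG\,dy\,d\tau/\tau$, where $0<\tau_1<r^2$. As $\cL w=|\partial u|^2\ge0$, the integral $\int\tilde nw\,dy$ increases with $\tau$, so it is $O(\cW)$ by \eqref{eq:top}. By \eqref{eq:dtau}, it follows that
\begin{equation}\label{eq:principle}
|G|\le\kappa w\ \text{ for a constant }\kappa\qquad\Longrightarrow\qquad\big|[\cL G]\big|\lesssim\kappa\cW .
\end{equation}
We apply this repeatedly, using \eqref{eq:point} to check the hypothesis.

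Let $\Theta''=-\varphi$ and $\Theta(0)=\Theta(1)=0$. As $\varphi$ is integrable on $(0,1)$, we have $|\Theta(u)|\lesssim w$. Since $\cL\Theta(u)=\frac12\varphi|\partial u|^2$, we obtain $[\varphi|\partial u|^2]\lesssim\cW$.

By \eqref{eq:Lrules} and \eqref{eq:Lphi}, $\cL(\varphi u_i^2)=-\sum_j\Gamma_j(u_i)+O(\varphi|\partial u|^2)$. Hence $[\mathcal G]\lesssim\cW$. In the same way,
\[
\cL(\varphi|p|^2)\le-\tfrac12\varphi|p|^2-\sum_{i,j}\Gamma_j(p^i)+C\eps^2\varphi|\partial u|^2 .
\]
As $\varphi|p|^2\lesssim\eps^2w$, the terms of $\cR$ involving $p$ contribute $O(\eps^2\cW)$.

The function $b=w^{3/2}$ of $u$ satisfies $b'^2/b+|b''|\lesssim\varphi$. So for any $g$,
\[
\cL(bg^2)\le2bg\,\cL g-\tfrac12b|\partial g|^2+Cg^2\varphi|\partial u|^2 .
\]
Taking $g=N^{ij}$, for which $\cL g=0$ and $|g|\lesssim\eps$, gives $[b|\partial N|^2]\lesssim\eps^2\cW$. Taking $g=N^{ij}_k$, for which $|\cL g|\lesssim|\partial N|$ and $|g|\lesssim\eps$, then gives $[b|\partial^2N|^2]\lesssim\eps^2\cW$. The lemma follows on letting $\tau_1\to0$.
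\end{proof}

We are now ready to prove the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
In this proof, unmarked integrals are over $y\in\R^d$, and $\equiv$ denotes equality up to $O(\int\eta\cR)$. Let $\mathsf D:=\partial_\theta+\langle v\rangle\cdot\nabla$. Smoothing the continuity equations for $\rho$ and $\rho Z$ gives $\partial_\theta a=-\dv(a\langle v\rangle)$ and $\partial_\theta(au)=-\dv(a\langle Zv\rangle)$. Hence
\begin{equation}\label{eq:Du}
\mathsf Du=-\sum_i\big(q^i_i+(\log a)_i\,q^i\big),\qquad\mathsf D(u_j)=(\mathsf Du)_j-\sum_iS^{ij}u_i .
\end{equation}
Moreover $\partial_\theta\chi=-v\cdot\nabla\chi$, and $|\langle v\rangle(y)-v(y')|\lesssim r+|y-y'|$, so $|\mathsf Dh|\lesssim\eps^2\eta$. Consequently
\begin{equation}\label{eq:dtheta}
\partial_\theta\int nG=\int n\,\mathsf DG+O\Big(\eps^2\int\eta|G|\Big).
\end{equation}

\emph{Step 1: the derivative in $\theta$.} Let $L:=\varphi\sum_j\sigma_ju_j^2$ and $U^j:=\varphi'u_j^2+2\varphi u_{jj}$. By \eqref{eq:qS} and \eqref{eq:Gamma},
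\begin{equation}\label{eq:small}
|U^j|+|\partial(\varphi u_i)|+\varphi|\partial u|\lesssim(\varphi\mathcal G)^{1/2},\qquad\eps^2\varphi\big(|q|^2+|\partial q|^2\big)\lesssim\cR .
\end{equation}
Apply \eqref{eq:dtheta} and \eqref{eq:Du} to $L$, and integrate the term $2n\varphi u_j(\mathsf Du)_j$ by parts. The terms containing $\partial n$ or $\partial\log a$ are $O(\eta\cR)$, by \eqref{eq:weight} and \eqref{eq:small}. This gives
\[
\partial_\theta\int nL\equiv\int n\sum_{i,j}\sigma_j\big(q^i_iU^j-2\varphi S^{ij}u_iu_j\big).
\]
Expanding both sides verifies the identity
\[
q^i_iU^j-2\Gamma_j(q^i,u_i)=\big(q^iU^j\big)_i-2\big(q^i(\varphi u_i)_j\big)_j .
\]
After integration by parts against $n$, its right-hand side contributes $O(\int\eta\cR)$, again by \eqref{eq:weight} and \eqref{eq:small}. Hence
\begin{equation}\label{eq:step1}
\partial_\theta\int nL\equiv2\int n\sum_{i,j}\sigma_j\big(\Gamma_j(q^i,u_i)-\varphi S^{ij}u_iu_j\big).
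\end{equation}

\emph{Step 2: the derivative in $\tau$.} Let $J:=\varphi\sum_i\sigma_iq^iu_i$. By \eqref{eq:dtau}, \eqref{eq:Lrules} and \eqref{eq:Lphi},
\[
\tau\partial_\tau\int nJ\equiv-\int n\sum_{i,j}\sigma_i\big(\Gamma_j(q^i,u_i)-\varphi S^{ij}u_iu_j\big).
\]
When twice this is added to \eqref{eq:step1}, only mixed pairs survive. For these $S^{ij}=N^{ij}+O(\eps^2)$, so
\begin{equation}\label{eq:step2}
\partial_\theta\int nL+2\tau\partial_\tau\int nJ\equiv-4\sum_{\rm mixed}\sigma_i\int n\,\Gamma_j(q^i,u_i)+4\sum_{\rm mixed}\sigma_i\int n\,N^{ij}\varphi u_iu_j .
\end{equation}
Let $\mathcal D:=\sum_{\rm mixed}\Gamma_j(u_i)$; this is the dissipation. By \eqref{eq:qS} and the Cauchy--Schwarz inequality for $\Gamma_j$,
\[
\sigma_i\Gamma_j(q^i,u_i)\ge\tfrac12|\lambda_i|\,\Gamma_j(u_i)-C\,\Gamma_j(p^i).
\]
So the first term on the right of \eqref{eq:step2} is at most $-c\int n\mathcal D+C\int\eta\cR$.

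\emph{Step 3: the remaining term.} Fix a mixed pair $(i,j)$, and write $P:=\varphi u_iu_j$ and $g:=N^{ij}$. By \eqref{eq:Lrules} and \eqref{eq:Lphi}, $\cL P=P-\sum_k\Gamma_k(u_i,u_j)+O(\eps^2\mathcal G)$. Also $\cL(gP)=g\cL P-\partial g\cdot\partial P$. Using \eqref{eq:dtau}, and integrating the term $\partial g\cdot\partial P$ by parts, we obtain
\[
\int ngP\equiv\tau\partial_\tau\int ngP+\int ng\sum_k\Gamma_k(u_i,u_j)-\int nP\sum_kg_{kk}.
\]
For each $k$, one of the pairs $(i,k)$ and $(j,k)$ is mixed, so $|\Gamma_k(u_i,u_j)|\le(\mathcal D\mathcal G)^{1/2}$. By \eqref{eq:Gamma}, $|P|\lesssim w^{3/4}\mathcal D^{1/2}$. The last two integrands are therefore bounded by
\[
Cn\,\mathcal D^{1/2}\big(\eps\,\mathcal G^{1/2}+w^{3/4}|\partial^2N|\big)\lesssim n\,(\mathcal D\cR)^{1/2}.
\]
They can be absorbed by the term $-c\int n\mathcal D$ from Step 2, at the cost of $C\int\eta\cR$. Setting $\tilde J:=J-2\sum_{\rm mixed}\sigma_iN^{ij}\varphi u_iu_j$, we have shown that
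\begin{equation}\label{eq:step3}
\partial_\theta\int nL+2\tau\partial_\tau\int n\tilde J\le C\int\eta\cR .
\end{equation}

\emph{Step 4: integration.} By \eqref{eq:qS} and \eqref{eq:point}, if $\eps_0$ is small then
\[
c\,\varphi|\partial u|^2-C\eps^2w\ \le\ \tilde J\ \le\ Cw .
\]
So $\int n\tilde J\ge c\cF_\theta-C\eps^2\cW_\theta$ at $\tau=r^2$. As $\tau\to0$, we have $w\to0$ almost everywhere, so $\int n\tilde J\to0$ boundedly. Integrate \eqref{eq:step3} against $d\theta\,d\tau/\tau$ over $[0,1]\times[\tau_1,r^2]$, let $\tau_1\to0$, and apply Lemma~\ref{lem:budget}. This gives \eqref{eq:energy}.

To prove \eqref{eq:V}, take $\tau=r^2$. The definition of $\cL$ gives
\[
\tfrac12r\,\partial_r\cV_\theta=\int a\chi|\partial u|^2-\tfrac12\int\partial\chi\cdot\partial(aw),
\]
while \eqref{eq:Du} and \eqref{eq:dtheta}, with one integration by parts, give
\[
\partial_\theta\cV_\theta=-2\int a\chi\,q\cdot\partial u+\int a(1-2u)\,q\cdot\partial\chi+O\Big(\eps^2\int\eta w\Big).
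\]
Now $|\partial\chi|\lesssim\eps^2\eta$, and $|\partial u|^2+|q\cdot\partial u|\lesssim\varphi|\partial u|^2+\eps^2w$. So \eqref{eq:V} follows from \eqref{eq:top}.
\end{proof}

In order to work in charts, we need to know that $\cE$ depends very little on what happens far from the support of $\chi$.

\begin{lem}\label{lem:local}
Suppose that two configurations have the same $\chi$, have densities $1+O(\eps^2)$, and agree almost everywhere within distance $\ell\ge r$ of $\supp\chi$. Then their values of $\cE$ differ by $O(e^{-c\ell/r}\int\eta)$.
\end{lem}

\begin{proof}
If $\dist(y,\supp\chi)\le\ell/2$, then the two values of each of $a$, $u$ and $\partial u$ differ by $O(e^{-\ell^2/16\tau})$. The function $\varphi\sum_j\sigma_ju_j^2$ of $(u,\partial u)$ has bounded gradient on the convex set $\{|\partial u|\le Cw^{3/4}\}$, which contains both values by \eqref{eq:point}. So these $y$ contribute $O(e^{-c\ell/r}\int\eta)$. For the remaining $y$ we have $h\lesssim\eta^2\le e^{-\ell/2r}\eta$, and we apply Lemma~\ref{lem:budget} to each configuration, noting that $\cW\lesssim\int\eta$.
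\end{proof}

\section{Invariant sets}\label{sec:sets}

In this section $T$ is as in Theorem~\ref{thm:wall}, and constants may depend on $M$, $T$ and $\omega$. Let $E^u\oplus E^s$ be the hyperbolic splitting. Define a continuous Euclidean norm on the tangent spaces by
\[
\|v^u+v^s\|_x^2:=\alpha(x)\big(|v^u|^2+|v^s|^2\big),
\]
where $\alpha(x)>0$ is chosen so that its volume element is the Riemannian one. A $T$-invariant set is invariant under every iterate. So we may replace $T$ by an iterate, and assume that in this norm $DT$ expands $E^u$, and contracts $E^s$, by a factor of at least $2$.

We need three elementary lemmas. The first is a standard estimate for the regularity of the splitting.

\begin{lem}\label{lem:split}
There is $\kappa\in(0,1/2]$ such that $E^u$, $E^s$ and $\|\cdot\|_x$ have modulus of continuity a multiple of $\delta\mapsto\omega(\delta^\kappa)$.
\end{lem}

\begin{proof}
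Let $\dist(x,y)\le\delta$, with $\delta$ small. Then $\dist(T^{-t}x,T^{-t}y)\le\delta^{1/2}$ for $0\le t\le t_0$, where $t_0\ge c\log(1/\delta)$. Transport $E^u(T^{-t}y)$ to $T^{-t}x$ by parallel transport. By uniform continuity, the result is the graph of a linear map $E^u\to E^s$ of small norm $\alpha_t$. The action of $DT$ on such graphs divides the norm by at least $4$. So $\alpha_{t-1}\le\frac12\alpha_t+C\omega(\delta^{1/2})$, and $\alpha_0\lesssim2^{-t_0}+\omega(\delta^{1/2})$. This is $O(\omega(\delta^\kappa))$ for small $\kappa$, since $\omega(s)\ge s\,\omega(1)$ for $s\le1$. The same argument applies to $E^s$, and the assertion about the norm follows.
\end{proof}

\begin{lem}\label{lem:doubling}
If $0<m(A)<1$, then $W_A(r)\ge c_Ar^C$ for $0<r\le1$, and for each $\beta>0$,
\[
r^{-d}\iint|1_A(x)-1_A(x')|\,e^{-\beta\dist(x,x')/r}\,dm\,dm\le C_\beta W_A(r).
\]
\end{lem}

\begin{proof}
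If $\dist(x,x')<3r/2$, then every $x''$ within $r/4$ of a midpoint of $x$ and $x'$ is within $r$ of both. Averaging the triangle inequality for $1_A$ over these $x''$ gives $W_A(3r/2)\le CW_A(r)$. Hence $W_A(sr)\le Cs^CW_A(r)$ for all $s\ge1$. Both assertions follow, as $W_A(s)>0$ when $s$ exceeds the diameter of $M$.
\end{proof}

\begin{lem}\label{lem:extend}
Let $B\subset\R^d$ be a ball centred at $0$, and let $X$ be a $C^1$ vector field on $2B$ with $X(0)=0$, $\|DX\|\lesssim\eps$ and $|\dv X|\lesssim\eps^2$. Then $X|_B$ has a $C^1$ extension to $\R^d$ satisfying the same bounds, with larger constants.
\end{lem}

\begin{proof}
By scaling we may assume that $B$ is the unit ball. Set
\[
H^{ij}(z):=\int_0^1t^{d-2}\big(X^i(tz)z_j-X^j(tz)z_i\big)\,dt,\qquad e(z):=\int_0^1t^{d-1}(\dv X)(tz)\,dt .
\]
Then $H$ is antisymmetric, its $C^1$ norm is $O(\eps)$, and $\sum_j\partial H^{ij}/\partial z_j=X^i-e\,z_i$. Let $\zeta$ be a smooth cutoff, equal to $1$ on $B$ and supported in $2B$. The field $\zeta X+H\nabla\zeta$ has divergence $\zeta\dv X+e\,z\cdot\nabla\zeta=O(\eps^2)$, and is the required extension.
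\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Write $W:=W_A$, and define
\[
V(r):=\iint1_A(x)\,1_{M\setminus A}(x')\,(4\pi r^2)^{-d/2}\exp\Big(-\frac{\|\exp_x^{-1}x'\|_x^2}{4r^2}\Big)\,dm\,dm,
\]
where the integral is over pairs at distance less than half the injectivity radius. By Lemma~\ref{lem:doubling}, $V\asymp W$ for small $r$. Let $\delta>0$ be small, depending on $A$, and set $\eps:=\omega(\delta^\kappa)$, so that $\delta\lesssim\eps^2$. We will show that
\begin{equation}\label{eq:block}
\big|\log V(r)-\log V(\delta^3)\big|\lesssim\eps+\eps^2\log(1/\delta)\qquad(\delta^6\le r\le\delta^3).
\end{equation}
For $r$ in this range, Lemma~\ref{lem:doubling} gives $e^{-c\delta/r}\le\eps^2W(r)$, so errors of size $O(e^{-c\delta/r})$ are harmless.

\emph{Step 1: charts.} Let $\sigma_i=1$ for $i\le\dim E^u$, and $\sigma_i=-1$ otherwise. Call a matrix \emph{split} if it commutes with $\mathrm{diag}(\sigma_i)$. The quantities in Section~\ref{sec:energy} are unchanged by translations and by split orthogonal maps.

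Choose a $C^1$ partition of unity $(\chi_k)$ on $M$, such that $\chi_k$ is supported in the $\delta$-ball about a point $x_k$, $|\nabla\chi_k|\lesssim1/\delta$, and the $x_k$ are $\delta/4$-separated. Let $\psi_k$ be the composition of $\exp_{x_k}$ with a linear isometry $\R^d\to(T_{x_k}M,\|\cdot\|_{x_k})$ which sends the two coordinate subspaces to $E^u$ and $E^s$. Let $B\subset\R^d$ be a ball centred at $0$, of radius a fixed multiple of $\delta$, containing the $\delta$-neighbourhood of $\psi_k^{-1}(\supp\chi_k)$ for every $k$. On $B$, let $\rho^k$ be the density of $m$ in the chart $\psi_k$, and let $Z^k:=1_A\circ\psi_k$. Outside $B$, let $\rho^k:=1$ and $Z^k:=0$. Then $\rho^k=1+O(\delta)$.

Consider a pair $(k,l)$ for which $\chi_{kl}:=\chi_k\cdot(\chi_l\circ T)$ is not identically zero. For each $k$ there are $O(1)$ such $l$. Let $g:=\psi_l^{-1}\circ T\circ\psi_k$ on $2B$. By Lemma~\ref{lem:split}, $Dg=L+O(\eps)$ on $2B$, where $L$ is a constant split matrix with $|\det L|=1$, which expands the first coordinate subspace, and contracts the second, by a factor of at least $2$. Take the singular value decomposition of each block of $L$. After changing the two charts by split orthogonal maps and a translation, we have
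\[
g=e^\Lambda\circ(\mathrm{id}+X)\quad\text{on }2B,
\]
where $\Lambda$ is as in Proposition~\ref{prop:energy}, $X(0)=0$ and $\|DX\|\lesssim\eps$. As $T$ preserves volume, $\det(I+DX)=1+O(\delta)$, and therefore $|\dv X|\lesssim\eps^2$. Extend $X|_B$ by Lemma~\ref{lem:extend}. Since $|\nabla\chi_{kl}|\lesssim1/\delta\lesssim\eps^2/r$, Proposition~\ref{prop:energy} applies to $(\rho^k,Z^k,\chi_{kl}\circ\psi_k)$, with $K$ depending only on $M$, $T$ and $\omega$. Denote the resulting quantities by $\cE^{kl}_\theta$, $\cF^{kl}_\theta$, $\cV^{kl}_\theta$ and $\cW^{kl}_\theta$.

\emph{Step 2: the flux is small.} The maps $\Phi_\theta$ are uniformly bi-Lipschitz, so
\begin{equation}\label{eq:Wkl}
\cW_\theta^{kl}\lesssim r^{-d}\iint|Z^k(z)-Z^k(z')|\,e^{-c(\dist(z,\,\psi_k^{-1}\supp\chi_k)+|z-z'|)/r}\,dz\,dz' .
\end{equation}
Pairs $(z,z')\notin B\times B$ contribute $O(\delta^de^{-c\delta/r})$. The sets $\psi_k(B)$ have bounded multiplicity, so by Lemma~\ref{lem:doubling} the right-hand side of \eqref{eq:Wkl}, summed over $(k,l)$, is $O(W(r))$.

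Let $\cE^k$ be the value of $\cE$ for $(\rho^k,Z^k,\chi_k\circ\psi_k)$. By additivity, $\sum_l\cE_0^{kl}=\cE^k$. At $\theta=1$, the cutoff of the configuration is $\chi_{kl}\circ T^{-1}\circ\psi_l$. As $A$ and $m$ are invariant, its other two components agree almost everywhere with $(\rho^l,Z^l)$ within distance $c\delta$ of the support of this cutoff. Since $\sum_k\chi_{kl}\circ T^{-1}=\chi_l$, Lemma~\ref{lem:local} gives
\[
\sum_{k,l}\cE_1^{kl}=\sum_l\cE^l+O(e^{-c\delta/r})=\sum_{k,l}\cE_0^{kl}+O(\eps^2W(r)).
\]
Summing \eqref{eq:energy} over $(k,l)$, we conclude that
\begin{equation}\label{eq:flux}
\sum_{k,l}\int_0^1\cF_\theta^{kl}\,d\theta\lesssim\eps^2W(r).
\end{equation}

\emph{Step 3: the boundary decays slowly.} Let $\tilde V(r):=\sum_{k,l}\int_0^1\cV_\theta^{kl}\,d\theta$. By \eqref{eq:V} and \eqref{eq:flux},
\begin{equation}\label{eq:Vtilde}
|r\,\tilde V'(r)|+\Big|\tilde V(r)-\sum_{k,l}\cV_0^{kl}\Big|\lesssim\eps^2W(r).
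\end{equation}
We claim that $\sum_{k,l}\cV_0^{kl}=V(r)+O(\eps W(r))$. Dropping the index $k$ on the right, we have
\[
\sum_l\cV_0^{kl}=\iiint\frac{\chi(\psi y)}{a(y)}\,Z(z)\big(1-Z(z')\big)\,\rho(z)\rho(z')\,\gamma_{r^2}(y-z)\gamma_{r^2}(y-z')\,dy\,dz\,dz' .
\]
Replace $a(y)$ by $1$ and $\chi(\psi y)$ by $\chi(\psi z)$, and integrate over $y$. This leaves the kernel $\gamma_{2r^2}(z-z')$. For $z,z'\in B$, with $x=\psi z$ and $x'=\psi z'$, Lemma~\ref{lem:split} gives $|z-z'|=(1+O(\eps))\|\exp_x^{-1}x'\|_x$. So this kernel differs from the one defining $V$ by $O(\eps r^{-d}e^{-c|z-z'|/r})$. Each of these replacements costs at most $C\eps$ times the right-hand side of \eqref{eq:Wkl}, plus $O(\delta^de^{-c\delta/r})$. Summing over $k$ proves the claim.

As $V\asymp W$, the claim and \eqref{eq:Vtilde} show that $\tilde V=(1+O(\eps))V$ and $|r\tilde V'/\tilde V|\lesssim\eps^2$. This proves \eqref{eq:block}.

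\emph{Step 4: conclusion.} Apply \eqref{eq:block} with $\delta_j:=2^{-2^j}$ and $\eps_j:=\omega(\delta_j^\kappa)$, for all large $j$. We have $\delta_j^6=\delta_{j+1}^3$, and
\[
\eps_j+\eps_j^2\log(1/\delta_j)\lesssim2^{-j}+2^j\eps_j^2\lesssim2^{-j}+\int_{\delta_j^\kappa}^{\delta_{j-1}^\kappa}\frac{\omega(s)^2}{s}\,ds .
\]
Summing over those $j$ with $\delta_j^3\ge r$ gives $\log V(r)\ge-C_A-C\int_r^1\omega(s)^2/s\,ds$, which is the required bound.

If $\omega$ is square Dini, this bound contradicts $W_A(r)\to0$, so $T$ is ergodic. The same argument applies to every iterate of $T$.
\end{proof}

\section{The Bernoulli property}\label{sec:bernoulli}

Now let $T$ be as in Theorem~\ref{thm:main}, and let $\cP$ be a Markov partition. We use the following facts from \cite[Chapter~3]{Bow}. There is a subshift of finite type $\Sigma$, and a continuous finite-to-one semiconjugacy $\pi:\Sigma\to M$, which is injective over orbits avoiding $\partial\cP$. The boundary $\partial\cP$ is the union of two closed nowhere dense sets, one forward invariant and the other backward invariant. By Theorem~\ref{thm:wall}, $m$ is ergodic, so $m(\partial\cP)=0$. We may therefore regard $m$ as a measure on $\Sigma$.

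Let $h_n:=H(\xi_0\mid\xi_{-1},\dots,\xi_{-n})$. This sequence decreases to the entropy $h$ of $(T,m)$. The mutual information between the past and $(\xi_0,\dots,\xi_{n-1})$ is $H(\xi_0,\dots,\xi_{n-1})-nh$, so
\begin{equation}\label{eq:excess}
I(0)=\sum_{n\ge0}(h_n-h).
\end{equation}
Write $J_T:=|\det DT|_{E^u}|$. Ruelle's inequality \cite{Ru} bounds the entropy of any invariant measure of a $C^1$ Anosov diffeomorphism by the integral of $\log J_T$. Sun \& Tian \cite{ST} proved the reverse inequality for an invariant volume, in class $C^1$, so
\begin{equation}\label{eq:pesin}
h=\int\log J_T\,dm .
\end{equation}

\begin{prop}\label{prop:rate}
There is $c>0$ such that $h_n-h\lesssim\omega(e^{-cn})^2$. In particular, $I(0)<\infty$.
\end{prop}

\begin{proof}
Embed $M$ in a Euclidean space $\R^D$. Let $r>0$ be small, and let $\eps:=\omega(r^\kappa)$, with $\kappa$ as in Lemma~\ref{lem:split}. Mollify $T$ at scale $r$ in charts, with an even kernel, and project back to $M$. This gives a smooth map $S:M\to M$ with
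\[
|S-T|\lesssim r\eps,\qquad\|DS-DT\|\lesssim\eps,\qquad\|D^2S\|\lesssim\eps/r .
\]
The map $S$ need not preserve volume. It is Anosov, with constants independent of $r$. By structural stability and shadowing \cite[\S\S18.1--18.2]{KH}, there is a homeomorphism $\Psi$ with $\Psi\circ T=S\circ\Psi$ and $\dist(\Psi x,x)\lesssim r\eps$. We first show that
\begin{equation}\label{eq:second}
\int\log J_S\circ\Psi\,dm=\int\log J_T\,dm+O(\eps^2).
\end{equation}

Let $\mathrm{pr}_x$ be the orthogonal projection of $\R^D$ onto $T_xM$, and let $\iota_x:=\mathrm{pr}_{\Psi x}|_{T_xM}$. Define a linear cocycle over $T$ by $B(x):=\iota_{Tx}^{-1}\circ DS(\Psi x)\circ\iota_x$. The bounds above give
\[
B(x)=DT(x)+\mathrm{pr}_{Tx}\circ D(S-T)(x)+O(\eps^2).
\]
As the action of $DT$ on graphs over $E^u$ is a contraction in an adapted norm, the unstable bundle of $B$ is the graph of a continuous map $G:E^u\to E^s$ with $\|G\|\lesssim\eps$. Let $\pi^u$ be the projection onto $E^u$ along $E^s$. Then $\log J_S\circ\Psi$ is cohomologous to
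\[
\log\big|\det\big(\pi^uB(I+G)|_{E^u}\big)\big|=\log J_T+\tr\big(\Pi\circ D(S-T)\big)+O(\eps^2),
\]
where $\Pi(x):=\pi^u\circ DT(x)^{-1}\circ\mathrm{pr}_{Tx}$. The trace is a sum of $D$ terms $Y\cdot\nabla f$, where $Y$ is a column of $\Pi$ and $f$ is a component of $S-T$. By Lemma~\ref{lem:split}, there is a smooth vector field $\tilde Y$ with $|Y-\tilde Y|\lesssim\eps$ and $|\dv\tilde Y|\lesssim\eps/r$. Hence
\[
\int Y\cdot\nabla f\,dm=-\int f\dv\tilde Y\,dm+O(\eps^2)=O(\eps^2),
\]
which proves \eqref{eq:second}.

Next let $\phi:=\log J_S\circ\Psi\circ\pi$, and consider two sequences in $\Sigma$ which agree in coordinates $-n,\dots,n$. As $\Psi$ is close to the identity, the corresponding $S$-orbits stay within a small fixed distance for $|t|\le n-O(1)$. By hyperbolicity, they are exponentially close in $n$ for $|t|\le n/2$. Since $DS$ is $O(1/r)$-Lipschitz, the recursion in the proof of Lemma~\ref{lem:split} shows that the two values of $\phi$ differ by $O(\lambda^n/r)$, where $\lambda\in(0,1)$ is independent of $r$.

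Let $\mu_n$ be the $2n$-step Markov measure on $\Sigma$ which agrees with $m$ on cylinders of length $2n+1$. Its entropy is $h_{2n}$. As $\pi$ is finite-to-one, this is also the entropy of $(\Psi\circ\pi)_*\mu_n$ for $S$. By Ruelle's inequality for $S$, together with \eqref{eq:second} and \eqref{eq:pesin},
\[
h_{2n}\le\int\phi\,d\mu_n\le\int\phi\,dm+C\lambda^n/r\le h+C\eps^2+C\lambda^n/r .
\]
Taking $r=\lambda^{n/3}$ gives the first assertion. The second follows from \eqref{eq:excess}, as $\sum_n\omega(e^{-cn})^2<\infty$.
\end{proof}

The remaining argument is standard (cf.\ \cite{Br}).

\begin{proof}[Proof of Theorem~\ref{thm:main}, and of {\rm(a)$\Rightarrow$(b)} in Theorem~\ref{thm:sharp}]
By the Rokhlin--Sinai theorem \cite{RS}, the past and future tail $\sigma$-algebras of $(\xi_t)$ coincide modulo null sets. Every finite partition measurable with respect to this tail $\sigma$-algebra therefore has entropy at most $I(0)$, which is finite by Proposition~\ref{prop:rate}. So the tail $\sigma$-algebra has an atom. The images of this atom under $T$ are atoms of equal measure, so it is invariant under some iterate of $T$. By Theorem~\ref{thm:wall} it has full measure, and the tail $\sigma$-algebra is trivial.

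As $I(0)<\infty$, the joint law of $(\xi_t)_{t<0}$ and $(\xi_t)_{t\ge0}$ has a density $p$ with respect to the product $\nu$ of their laws, and $p\log p\in L^1(\nu)$. Let $p_n$ be the conditional expectation of $p$, under $\nu$, given $(\xi_t)_{t<0}$ and $(\xi_t)_{t\ge n}$. Then $I(n)=\int p_n\log p_n\,d\nu$. Since $\nu$ is a product measure and the future tail is trivial, the reverse martingale $p_n$ converges to the conditional expectation of $p$ given the past, which is $1$. By Jensen's inequality, the functions $p_n\log p_n$ are uniformly integrable. Hence $I(n)\to0$.

By Pinsker's inequality, the generating partition $\cP$ is weak Bernoulli. The theorem of Friedman \& Ornstein \cite{FO} then shows that $(T,m)$ is isomorphic to a Bernoulli shift.
\end{proof}

\section{Sharpness, and further remarks}\label{sec:sharp}

The implication (b)$\Rightarrow$(c) in Theorem~\ref{thm:sharp} is immediate, so it remains to prove the following.

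\begin{prop}\label{prop:example}
If $\omega$ is not square Dini, then there is an area-preserving Anosov diffeomorphism of $\T^2$ of class $C^{1,\omega}$, with a Markov partition for which $I(0)=\infty$.
\end{prop}

\begin{proof}
Let $N_j:=2^{2^j}$, $\omega_j:=\omega(1/N_j)$ and $c_j:=\omega_j-\omega_{j+1}$. By hypothesis, $\sum_j2^j\omega_j^2=\infty$. Since $2^{j/2}\omega_j=\sum_{i\ge j}2^{-(i-j)/2}\,2^{i/2}c_i$, Young's inequality shows that $\sum_j2^jc_j^2=\infty$. This sum still diverges when restricted to $\mathcal J:=\{j\ge j_0:c_j\ge2^{-j}\}$, where $j_0$ is large. Define
\[
g(x):=\sum_{j\in\mathcal J}\frac{c_j}{2\pi N_j}\sin(2\pi N_jx),\qquad T(x,y):=(10x+g(x)-y,\ x).
\]
Then $T$ preserves area. For large $j_0$ we have $|g'|\le1$, and $T$ is $C^1$-close to a hyperbolic automorphism, so it is Anosov.

To see that $T$ is of class $C^{1,\omega}$, let $|x-x'|=s$. The terms with $N_js\ge1$ contribute at most $2\omega(s)$ to $|g'(x)-g'(x')|$. The other terms contribute at most $2\pi s\sum c_jN_j$. If $k$ is the largest index in this sum, then the earlier terms total $O(N_{k-1})$, and $N_{k-1}\le2^{-k}N_k\le c_kN_k$. Moreover $c_kN_k\le\omega(1/N_k)N_k\le\omega(s)/s$, by concavity. So $|g'(x)-g'(x')|\lesssim\omega(s)$.

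Fix $j\in\mathcal J$ and write $N:=N_j$. Let $\tilde g$ be the sum of the terms of $g$ with index less than $j$, and let $\tilde T$ be the corresponding map. Put $b:=g'-\tilde g'$. Then
\[
|g-\tilde g|\lesssim N^{-1},\qquad|\tilde g''|\lesssim N^{1/2},\qquad\|b\|_2^2\ge c_j^2/2 .
\]
We claim that the entropies of area for the two maps satisfy
\begin{equation}\label{eq:drop}
h(T)\le h(\tilde T)-c\,c_j^2+CN^{-1/2}.
\end{equation}

Write $T^t(x_0,x_{-1})=(x_t,x_{t-1})$. Let $D_t$ and $\tilde D_t$ be the solutions, with values in $[8,12]$, of
\[
D_t=10+g'(x_t)-1/D_{t-1},\qquad\tilde D_t=10+\tilde g'(x_t)-1/\tilde D_{t-1}\qquad(t\in\Z).
\]
The vector $(D_{t-1},1)$ spans $E^u$ at $(x_t,x_{t-1})$, so $h(T)=\int\log D_0\,dm$ by \eqref{eq:pesin}. Changing the coefficient at time $-t$ in these recursions affects the solution at time $0$ by at most $64^{-t}$ times as much, while $T^{\pm1}$ are $12$-Lipschitz in the maximum norm. Hence $\tilde D_0$ is an $O(N^{1/2})$-Lipschitz function on $\T^2$. Also $\tilde D_0$ changes by $O(N^{-1/2})$ if the $T$-orbit is replaced by the $\tilde T$-orbit of the same point, so
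\[
\int\log\tilde D_0\,dm=h(\tilde T)+O(N^{-1/2}).
\]

Let $e_t:=D_t/\tilde D_t-1\in[-1/2,1/2]$ and $k_t:=(\tilde D_t\tilde D_{t-1})^{-1}\le1/64$. Then
\[
e_t=\frac{b(x_t)}{\tilde D_t}+k_t\,\frac{e_{t-1}}{1+e_{t-1}}\ \le\ \frac{b(x_t)}{\tilde D_t}+k_te_{t-1}.
\]
The equality shows that $\|e_0\|_2\gtrsim\|b\|_2$. Iterating the inequality, and using invariance of area, gives
\[
\int e_0\,dm\le\int b(x_0)\,G\,dm,\qquad\text{where }G:=\tilde D_0^{-1}\sum_{t\ge0}k_1\cdots k_t .
\]
The function $G$ is $O(N^{1/2})$-Lipschitz, and $b$ is the derivative of $g-\tilde g$. Integration by parts therefore bounds the last integral by $CN^{-1/2}$. As $\log(1+e_0)\le e_0-e_0^2/4$, the claim \eqref{eq:drop} follows.

Let $\cP$ be a Markov partition for $T$ whose boundary consists of finitely many $C^1$ arcs. We take its diameter small enough that it is also a generator for all the maps $\tilde T$. Let $h_n$ and $\tilde h_n$ be the conditional entropies of Section~\ref{sec:bernoulli}, for this partition and the maps $T$ and $\tilde T$. For $0\le t\le n\le2^j/10$, we have $\dist(T^tx,\tilde T^tx)\lesssim12^n/N$. So the two itineraries of length $n+1$ agree outside a set of area $O(n12^n/N)=O(N^{-1/2})$. By Fano's inequality, $|h_n-\tilde h_n|\lesssim N^{-1/4}$. Since $\tilde h_n\ge h(\tilde T)$ and $c_j\ge2^{-j}$, it follows from \eqref{eq:drop} that
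\[
h_n-h(T)\ \ge\ c\,c_j^2-CN^{-1/4}\ \gtrsim\ c_j^2\qquad(n\le2^j/10)
\]
for all large $j\in\mathcal J$. Summing over $2^{j-1}/10<n\le2^j/10$, and then over $j$, formula \eqref{eq:excess} gives $I(0)=\infty$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:sharp} shows that the square Dini condition is necessary for finiteness of the mutual information. We have not shown that it is necessary for ergodicity, and we do not know whether the maps of Proposition~\ref{prop:example} are ergodic. Nor have we proved, for square Dini moduli, that holonomies between arbitrary transversals are absolutely continuous; no such property is used above.
\end{rem}

\begin{rem}
Every $C^1$ diffeomorphism is of class $C^{1,\omega}$ for some concave modulus, and $\int_r^1\omega(s)^2/s\,ds=o(\log(1/r))$ for every modulus. So Theorem~\ref{thm:wall} applies to all volume-preserving $C^1$ Anosov diffeomorphisms. It shows that a non-trivial invariant set must satisfy $W_A(r)\ge r^{o(1)}$. In particular, its indicator function lies in no Sobolev space of positive order.
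\end{rem}

\begin{rem}
Conservation of volume is what produces the square, in both parts of the proof. In Section~\ref{sec:sets} it gives $\dv X=O(\eps^2)$, so that the density in Proposition~\ref{prop:energy} stays within $O(\eps^2)$ of a constant. In Proposition~\ref{prop:rate} it allows the first order term to be removed by integration by parts. No such cancellation is available in Liv\v{s}ic's theorem, which concerns individual orbits, and for which the Dini condition is sharp \cite{JZ}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{An} D. V. Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature, \textit{Trudy Mat. Inst. Steklov} \textbf{90} (1967).

\bibitem{BE} D. Bakry \& M. \'Emery, Diffusions hypercontractives, in \textit{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math.~1123, Springer, 1985, 177--206.

\bibitem{BB} A. Baraviera \& C. Bonatti, Removing zero Lyapunov exponents, \textit{Ergodic Theory Dynam. Systems} \textbf{23} (2003), 1655--1670.

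\bibitem{Be} H. Berbee, Chains with infinite connections: uniqueness and Markov representation, \textit{Probab. Theory Related Fields} \textbf{76} (1987), 243--253.

\bibitem{BHS} N. Berger, C. Hoffman \& V. Sidoravicius, Non-uniqueness for specifications in $\ell^{2+\epsilon}$, \textit{Ergodic Theory Dynam. Systems} \textbf{38} (2018), 1342--1352.

\bibitem{Bou} H. Boukhecham, Existence of SRB measures for hyperbolic maps with weak regularity, preprint, 2022, arXiv:2205.15590.

\bibitem{Bow} R. Bowen, \textit{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math.~470, Springer, 1975.

\bibitem{Br} R. C. Bradley, On the strong mixing and weak Bernoulli conditions, \textit{Z. Wahrsch. Verw. Gebiete} \textbf{51} (1980), 49--54.

\bibitem{BS} M. Brin \& G. Stuck, \textit{Introduction to dynamical systems}, Cambridge University Press, 2002.

\bibitem{DGT} N. Ding, S. Gan \& Y. Tong, SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms, preprint, 2026, arXiv:2607.13530.

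\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \textit{Geom. Funct. Anal.} \textbf{23} (2013), 532--569.

\bibitem{FRS} F. Faure, N. Roy \& J. Sj\"ostrand, Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances, \textit{Open Math. J.} \textbf{1} (2008), 35--81.

\bibitem{FO} N. A. Friedman \& D. S. Ornstein, On isomorphism of weak Bernoulli transformations, \textit{Adv. Math.} \textbf{5} (1970), 365--394.

\bibitem{JZ} O. Jenkinson \& H. Zhao, Sharpness of the Dini condition in Liv\v{s}ic's theorem and the Ma\~n\'e lemma, preprint, 2026, arXiv:2611.38520.

\bibitem{JO} A. Johansson \& A. \"Oberg, Square summability of variations of $g$-functions and uniqueness of $g$-measures, \textit{Math. Res. Lett.} \textbf{10} (2003), 587--601.

\bibitem{KH} A. Katok \& B. Hasselblatt, \textit{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

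\bibitem{LO} R. Lata{\l}a \& K. Oleszkiewicz, Between Sobolev and Poincar\'e, in \textit{Geometric aspects of functional analysis}, Lecture Notes in Math.~1745, Springer, 2000, 147--168.

\bibitem{NTV} F. Nazarov, S. Treil \& A. Volberg, Bellman function in stochastic control and harmonic analysis, \textit{Oper. Theory Adv. Appl.} \textbf{129} (2001), 393--423.

\bibitem{Qu} A. Quas, Non-ergodicity for $C^1$ expanding maps and $g$-measures, \textit{Ergodic Theory Dynam. Systems} \textbf{16} (1996), 531--543.

\bibitem{RY} C. Robinson \& L.-S. Young, Nonabsolutely continuous foliations for an Anosov diffeomorphism, \textit{Invent. Math.} \textbf{61} (1980), 159--176.

\bibitem{RS} V. A. Rokhlin \& Ya. G. Sinai, Construction and properties of invariant measurable partitions, \textit{Dokl. Akad. Nauk SSSR} \textbf{141} (1961), 1038--1041.

\bibitem{Ru} D. Ruelle, An inequality for the entropy of differentiable maps, \textit{Bol. Soc. Brasil. Mat.} \textbf{9} (1978), 83--87.

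\bibitem{SW} M. Shub \& A. Wilkinson, Pathological foliations and removable zero exponents, \textit{Invent. Math.} \textbf{139} (2000), 495--508.

\bibitem{ST} W. Sun \& X. Tian, Dominated splitting and Pesin's entropy formula, \textit{Discrete Contin. Dyn. Syst.} \textbf{32} (2012), 1421--1434.

\end{thebibliography}
\end{document}
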